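\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{Poisson road layout in first passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bal\'azs, Bhattacharjee, Das and Harper proposed to model roads by geodesics of first passage percolation (FPP), but had to carry out their analysis in exponential last passage percolation. We treat an undirected model with no known exact solution, the planar Euclidean FPP of Howard and Newman. Cars start throughout the plane and follow half-infinite geodesics in uniformly random directions. We prove that the roads used by cars coming from distance at least $n$ converge, after rescaling, to the isotropic Poisson line process. The correct scale is the standard deviation $\sigma(n)$ of the passage time over distance $n$. Marked with their traffic, the roads have improper Poisson line processes as their only subsequential limits. We also show that a unit disc is visited from distance $n$, or crossed by $n\sigma(n)$ cars, with probability of order exactly $1/\sigma(n)$. No assumption is made on the value of the fluctuation exponent. Its KPZ value $1/3$ gives the traffic exponent $1/4$.
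\end{abstract}

\section{Introduction}
A road map looks very different at different magnifications. Local streets bend around every obstacle, while the few roads that carry long-distance traffic are far apart and close to straight. This paper shows that such a hierarchy arises from cheapest routes in a homogeneous random landscape, and identifies the law of its top layers.

One family of probabilistic road models starts from the hierarchy. Aldous \cite{Ald} introduced scale-invariant random spatial networks, and Kendall \cite{Ken} and Kahn \cite{Kahn} constructed one from an improper Poisson line process: a dense family of independent straight roads, each marked with its importance. See also Blanc, Curien and Kahn \cite{BCK}. In these works the Poisson lines are postulated.

A second family starts from the landscape. In first passage percolation (FPP) the routes are the geodesics of a random metric, and they coalesce into highways. Hammersley and Welsh \cite{HW} already asked how sparse these highways are. Progress on this question was made by Ahlberg, Hanson and Hoffman \cite{AHH} and by Dembin, Elboim and Peled \cite{DEP}. The related absence of bi-infinite geodesics was proved for exponential last passage percolation (LPP) in \cite{BHS,BBS}, for lattice FPP under unproven hypotheses in \cite{Ale}, and recently for planar lattice FPP in the preprint \cite{OAI}.

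Bal\'azs, Bhattacharjee, Das and Harper \cite{BBDH} turned this picture into a traffic model, in which a car starts at every point and follows a half-infinite geodesic in a random direction. Lacking estimates for FPP, they worked in exponential LPP. They showed that a car reaches the origin from distance $n$ with probability of order $n^{-1/3}$, and that the number of cars through the origin has tail $m^{-1/4}$ up to a logarithm. They also showed that a road with order $n^{4/3}$ cars is found within distance $n^{1/3}$ with probability bounded away from zero. They expected the same behaviour in FPP, and guessed that busy roads are negatively correlated.

We study the traffic model in an actual FPP, the Euclidean model of Howard and Newman \cite{HN97,HN01}, with all directions allowed. Our starting point is the work of Basu, Sidoravicius and Sly \cite{BSS}. They proved that the passage time over distance $n$ is concentrated on the scale $\sigma(n)$ of its own standard deviation. We answer the following questions.
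\begin{enumerate}
\item How likely is a given place to be visited by a car from distance $n$? The probability is of order $1/\sigma(n)$ (Theorem \ref{t:depth}).
\item How likely is it to see $n\sigma(n)$ cars? The answer is the same, with no logarithmic correction (Theorem \ref{t:cars}).
\item What does the map of these roads look like? After rescaling, it converges to the Poisson line process (Theorems \ref{t:poisson} and \ref{t:traffic}).
\item How far away is the nearest busy road? With probability close to one, at a distance of order $\sigma(n)$ (Corollary \ref{c:dist}).
\end{enumerate}
The third answer is our main result. It derives the Poisson lines of the first family of models from the second. It also shows that busy roads neither repel nor attract each other on the scale of their spacing.

We do not determine the growth of $\sigma(n)$. The KPZ prediction is $\sigma(n)\asymp n^{1/3}$, and with this value our theorems give exactly the exponents of \cite{BBDH}. For recent bounds in rotationally invariant models see \cite{BSS2,ABR}, and for an account of announced results on KPZ universality see \cite{KPZEW}. We use none of these.

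\subsection{Why the roads are Poisson}
Geodesics of length $n$ wander by $w=\sqrt{n\sigma(n)}$, so there are about $n/w$ distinguishable directions. In each of them the long roads are about $w$ apart. A disc of radius $\sigma(n)$ is thus met by a road of a given direction with probability about $\sigma(n)/w=w/n$. We therefore have many rare events with a total mean of order one. To make this count we adapt the coalescence argument of Basu, Hoffman and Sly \cite{BHS} and the averaging arguments of \cite{BBB,BBDH}.

Two further facts are needed for a Poisson limit, and they are the main new steps. First, roads must not come in parallel bundles. In Section \ref{s:near} we show that two geodesics cannot stay close without merging for a positive fraction of their length. The use of Harris' inequality there is borrowed from \cite{DEP}.

Second, roads in different directions must be independent, although they cross the same terrain. In Section \ref{s:far} we sprinkle a few extra points in a thin tube. There are too few of them to change the law of the environment noticeably, as in the fluctuation bounds of \cite{NP,Cha19}, but enough to help any geodesic that runs along the tube. The gain detects the road and is a smooth function of passage times. Covariances of such functions are controlled by overlaps of geodesics, as in \cite{Cha14}, and geodesics in different directions hardly overlap.

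\section{Model, notations and results}
Fix $\alpha\ge2$ and let $\Pi$ be a Poisson process of intensity $1$ on $\RR^2$. A \emph{path} is a sequence $p_0,p_1,\dots$ of points of $\Pi$. Its cost is $\sum_i|p_{i+1}-p_i|^\alpha$, and we draw its edges as segments. Let $q(x)$ be the point of $\Pi$ nearest to $x\in\RR^2$. The \emph{passage time} $T(x,y)$ is the least cost of a path from $q(x)$ to $q(y)$. A \emph{geodesic} is a path all of whose finite pieces have least cost. We write $x\prec y$ if the vertex $x$ precedes the vertex $y$, and then call $y-x$ a \emph{chord}.

Almost surely any two points of $\Pi$ are joined by a unique geodesic. For each fixed angle $\varphi$, almost surely each point of $\Pi$ starts a unique half-infinite geodesic with asymptotic direction $e_\varphi=(\cos\varphi,\sin\varphi)$ \cite{HN97,HN01}. By uniqueness, the common vertices of two geodesics form a subpath of both. Since $\alpha\ge2$, the open disc having a geodesic edge as diameter contains no point of $\Pi$. Two such edges cannot cross, so geodesics that intersect as curves share a vertex. We refer to this as \emph{planarity}.

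Let $T_r=T(0,(r,0))$ and let $S_r$ be its standard deviation.

\begin{theorem}[\cite{BSS}]\label{t:BSS}
There are $\mu,\kappa,c,C>0$ and $a\in(0,\frac12)$ such that for $1\le r\le r'$ and $t>0$:
\begin{enumerate}[label=(\roman*),font=\normalfont]
\item $\PP(|T_r-\EE T_r|>tS_r)\le2e^{-ct^\kappa}$;
\item $cS_r\le\EE T_r-\mu r\le CS_r$;
\item $c(r'/r)^a\le S_{r'}/S_r\le C(r'/r)^{1-a}$.
\end{enumerate}
\end{theorem}
Parts (i) and (ii) are Theorems 1 and 3 of \cite{BSS}. Part (iii) is the growth bound for the concentration scale $Q_r$ in their multi-scale argument, a scale comparable to $S_r$. Theorem 1.1 of \cite{BSS}, whose routine verification is deferred there to a companion paper, places our model in their framework.

Let $\sigma(r)$ be the constant multiple of $\sup_{s\ge1}S_s\min\{(r/s)^a,(r/s)^{1-a}\}$ with $\sigma(1)=1$, and put $\sigma(r)=1$ for $r<1$. Then $\sigma(r)\asymp S_r$ for $r\ge1$, and
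\begin{equation}\label{e:growth}
t^a\le\sigma(tr)/\sigma(r)\le t^{1-a}\qquad(r,t\ge1).
\end{equation}
Here $\asymp$ means that the ratio stays between two positive constants.

The \emph{cars} $c=(u,\varphi)$ form a Poisson process on $\RR^2\times[0,2\pi)$ with intensity $du\,d\varphi/2\pi$, independent of $\Pi$. The \emph{route} $\Gamma_c$ is the half-infinite geodesic from $q(u)$ in direction $e_\varphi$. Let $N_r$ be the number of cars whose routes meet the disc $B(0,r)$, and let $D_r$ be the supremum of $|u|$ over these cars. Let $G_{r,n}$ be the event that some geodesic with both ends outside $B(0,n)$ meets $B(0,r)$.

\begin{theorem}\label{t:depth}
For all large $n$ and $1\le r\le\sigma(n)$,
\[
\PP(D_r\ge n)\asymp\PP(G_{r,n})\asymp\frac r{\sigma(n)}.
\]
\end{theorem}

\begin{theorem}\label{t:cars}
For all large $n$ and $1\le r\le\sigma(n)$,
\[
\PP\bigl(N_r\ge n\sigma(n)\bigr)\asymp\frac r{\sigma(n)}.
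\]
\end{theorem}
In particular $N_1$ is almost surely finite. If $\sigma(n)\asymp n^\chi$, then $\PP(N_1\ge m)\asymp m^{-\chi/(1+\chi)}$.

We turn to the layout. Write $\ell(y,\varphi)=ye_\varphi^\perp+\RR e_\varphi$. Let $d\ell$ be the motion invariant measure on unoriented lines that gives mass $1$ to the lines meeting $B(0,1)$. Let $\cR_n$ be the union of the routes of all cars with $|u|\ge n$. Closed sets carry the Fell topology, that is, local Hausdorff convergence.

\begin{theorem}\label{t:poisson}
There are numbers $s_n\asymp\sigma(n)$ such that, as $n\to\infty$, the set $\cR_n/s_n$ converges in distribution to the union of the lines of a Poisson process with intensity $d\ell$.
\end{theorem}

Call a car \emph{inbound} if $\langle u,e_\varphi\rangle<0$. For such a car, let $p_c$ be the first vertex of its route with $\langle p_c,e_\varphi\rangle\ge0$, and set
\[
y_c=\frac{\langle p_c,e_\varphi^\perp\rangle}{\sigma(n)},\qquad\ell_c=\ell(y_c,\varphi),\qquad
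\cM_n=\frac1{n\sigma(n)}\sum_{c\text{ inbound}}\delta_{\ell_c}.
\]
For a car passing near the origin, $\ell_c$ approximates $\Gamma_c/\sigma(n)$ (Lemma \ref{l:lines}). So $\cM_n$ records the traffic on all roads at once.

\begin{theorem}\label{t:traffic}
As $n\to\infty$, the measures $\cM_n$ are tight in the vague topology. Every subsequential limit has the form $\sum_im_i\delta_{\ell_i}$, where $(\ell_i,m_i)$ is a Poisson process with intensity $d\ell\,\nu(dm)$. The measure $\nu$ on $(0,\infty)$ has infinite mass and unbounded support. If $\sigma(n)\asymp n^\chi$, then $\nu([m,\infty))\asymp m^{-\chi/(1+\chi)}$ for all $m>0$.
\end{theorem}

\begin{corollary}\label{c:dist}
Let $L_n$ be the distance from the origin to the nearest edge used by at least $n\sigma(n)$ cars. There are $c,C>0$ such that for every $t>0$,
\[
\limsup_{n\to\infty}\PP\bigl(L_n<t\sigma(n)\bigr)\le Ct,\qquad
\limsup_{n\to\infty}\PP\bigl(L_n>t\sigma(n)\bigr)\le e^{-ct}.
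\]
\end{corollary}

\subsection{Further notations}\label{s:not}
Throughout, $n$ is large. Constants $c,C$ may depend on $\alpha$ and on parameters declared to be fixed. A quantity is \emph{negligible} if it is $O(n^{-A})$ for every $A$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. Put
\[
w(r)=\sqrt{r\sigma(r)},\qquad\theta(r)=w(r)/r,\qquad\Delta(x,y)=T(x,y)-\mu|x-y|.
\]
Without an argument, $\sigma,w,\theta$ are evaluated at $n$. Thus $w\theta=\sigma\ge n^a$ and $n^{-1/2}\le\theta\le n^{-a/2}$.

For $x=(x_1,x_2)$ let $\|x\|=|x_1|/n+|x_2|/w$. With $d=|x-y|\vee1$ and $\epsilon_0=a^2/10$, define
\[
H(x,y)=\Bigl(1+\frac nd\Bigr)(1+\|x\|+\|y\|),\qquad
Z=1\vee\sup_{x,y\in\RR^2}\frac{|\Delta(x,y)|}{\sigma(d)H(x,y)^{\epsilon_0}}.
\]
This variable measures the roughness of the environment around the horizontal axis. All its moments are bounded uniformly in $n$ (Lemma \ref{l:Z}). We also put
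\[
\widehat\theta(d)=\theta(d)\max\{d/n,n/d\}^{\epsilon_0/2}.
\]

By Lemma \ref{l:omega}, there is a sequence $\epsilon_n\to0$ such that w.o.p.\ the following hold for all $x,y\in\RR^2$.
\begin{enumerate}[label=($\Omega$\arabic*)]
\item $|\Delta(x,y)|\le(n+|x|+|y|)^{\epsilon_n}\sigma(|x-y|)$.
\item $B(x,(n+|x|)^{\epsilon_n})$ contains between $2$ and $(n+|x|)^{3\epsilon_n}$ points of $\Pi$.
\item If $x,y\in\Pi\cap B(0,10n)$, the geodesic between them has Euclidean length at most $C(|x-y|+n^{a/2})$.
\end{enumerate}
We call this event $\Omega_n$. On $\Omega_n$ we have $Z\le n^{\epsilon_n}$, and geodesic edges within polynomial distance of the origin have length at most $n^{o(1)}$. Moreover geodesics are nearly straight at all scales (Lemmas \ref{l:str1} and \ref{l:str2}). We will often use that the $r$-neighbourhood of a curve of length $L$ has area at most $2rL+\pi r^2$.

\section{Bounds for the distance a car can come from}\label{s:depth}
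An \emph{$n$-crossing} of $B(x,r)$ is a finite geodesic that meets $B(x,r)$, has its two ends outside $B(x,n)$, and has all other vertices inside $B(x,n)$. Its \emph{heading} is $\arg(v-x)$ modulo $\pi$, where $v$ is its last vertex. For an arc $I$ of $\RR/\pi\ZZ$, let $E(x,r,I)$ be the event that $B(x,r)$ has an $n$-crossing with heading in $I$.

\subsection{The number of roads in one direction}
Fix $k\ge1$ and let $Q_k=[-n/10,n/10]\times[-kw,kw]$. On $\Omega_n$, let $\cG_k$ be the family of all $n$-crossings of discs $B(x,w)$, $x\in Q_k$, with heading in $[-k\theta,k\theta]$. Off $\Omega_n$, let $\cG_k$ be empty. We orient its members from left to right. By Lemma \ref{l:str2}(a), each of them has the following properties.
\begin{enumerate}[label=(G\arabic*)]
\item It lies in $B(0,2n)\cap\{|x_2|\le CZw\}$ and runs from $\{x_1\le-n/2\}$ to $\{x_1\ge n/2\}$.
\item A chord of length $d\ge1$ has argument at most $\min\{CZ\widehat\theta(d),n^{o(1)}\theta(d)\}$ in absolute value. In particular, chords longer than $n^{a/2}$ have argument $o(1)$.
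\end{enumerate}
The \emph{middle part} of $\Gamma\in\cG_k$ is the set of its edges that meet $\{|x_1|\le n/5\}$. Let $M_k$ be the number of distinct middle parts.

\begin{proposition}\label{p:count}
For fixed $k$, every moment of $M_k$ is bounded uniformly in $n$.
\end{proposition}
\begin{proof}
Consider the strips $\{-0.45n\le x_1\le-0.25n\}$ and $\{0.25n\le x_1\le0.45n\}$. Take one geodesic for each middle part. In each strip choose a subarc of it that joins the two sides through the interior, and call this a crosscut.

Suppose the crosscuts of two geodesics intersect in both strips. By planarity the geodesics share a vertex near each strip, so they coincide between these vertices. By (G2) they then have the same middle part. Hence any two of our geodesics have disjoint crosscuts in at least one strip. In the left strip, ``disjoint from and below'' is a partial order, so it has a chain or an antichain of size at least $\sqrt{M_k}$. In either case, one of the strips contains at least $\sqrt{M_k}$ pairwise disjoint crosscuts. We treat the right strip, the left one being identical.

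Let $t_0\le t\le n^{\epsilon_0}$, where $t_0$ is a large constant, and work on $\{Z\le t\}$. Put
\[
K=\lceil t^{3/a}\rceil,\qquad m=\frac n{10K},\qquad\rho=w(\delta_0m),
\]
with $\delta_0$ from Lemma \ref{l:gate}. For $0\le j\le K$, record where a crosscut first meets the line $x_1=0.3n+jm$, and round the height down to a multiple of $\rho/2$. This gives points $z_0,\dots,z_K$, which we call its itinerary. By (G1), each $z_j$ takes at most $b\le Ctw/\rho\le CtK$ values. Since $tw=o(m)$, we have $m\le|z_{j+1}-z_j|\le2m$.

Disjoint crosscuts first meet each of these lines in the same vertical order. So at most $(K+1)b$ itineraries occur among them, and one itinerary is shared by at least $\sqrt{M_k}/((K+1)b)$ of them.

Fix an itinerary. Let $\mathcal A$ be the increasing event that some path in $B(0,2n)$ runs from $v_0$ to $v_K$ through vertices $v_j\in B(z_j,\rho)$, in order, and costs at most $\mu|v_0-v_K|+Ct^2\sigma$. Each crosscut with this itinerary contains such a path, by the definition of $Z$. Let
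\[
S=\sum_{j<K}\ \inf\{\Delta(x,y):x\in B(z_j,\rho),\ y\in B(z_{j+1},\rho)\}.
\]
On $\mathcal A$ the triangle inequality gives $S\le Ct^2\sigma$. On the other hand, Lemma \ref{l:gate} and \eqref{e:growth} give
\[
\EE S\ge cK\sigma(m)\ge c't^3\sigma,\qquad\|S\|_2\le CK\sigma(m).
\]
If $t_0$ is large, the Paley--Zygmund inequality yields $\PP(\mathcal A)\le1-c$. By the BK inequality (Proposition \ref{p:tools}), $l$ vertex-disjoint such paths exist with probability at most $(1-c)^l$.

There are at most $b^{K+1}$ itineraries, and $b$ and $K$ are polynomial in $t$. Therefore, for a suitable constant $C_1$,
\[
\PP(M_k\ge t^{C_1})\le\PP(Z>t)+e^{-t}\qquad(t_0\le t\le n^{\epsilon_0}).
\]
Larger values of $M_k$ have negligible probability, and $M_k\le\#(\Pi\cap B(0,2n))^2$ always holds. The claim follows from Lemma \ref{l:Z}.
\end{proof}

\subsection{Proof of Theorem \ref{t:depth} upper bound}
Partition $\RR/\pi\ZZ$ into $\lceil\pi/\theta\rceil$ equal arcs, which we call \emph{caps}.

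\begin{proposition}\label{p:caps}
Let $1\le r\le w$. Let $I,J$ be distinct caps whose midpoints are at distance $k\theta$. Then, with $C$ independent of $k$,
\begin{align}
\PP\bigl(E(0,r,I)\bigr)&\le C\frac rw,\label{e:one}\\
\PP\bigl(E(0,r,I)\cap E(0,r,J)\bigr)&\le C\frac rw\Bigl(k^{-1-a}+\frac rw\Bigr).\label{e:two}
\end{align}
\end{proposition}
\begin{proof}
Rotate so that $I$ is centred at $0$. On $\Omega_n$, every $x\in Q_1$ for which $E(x,r,I)$ occurs is within $r$ of one of $M_1$ middle parts. By ($\Omega$3), these points $x$ cover an area at most $CM_1rn$. Take expectations and use translation invariance. As $Q_1$ has area of order $nw$, this gives \eqref{e:one}.

For \eqref{e:two}, let $Q_1',\cG_1',M_1',Z'$ be the objects defined along the axis of $J$, and let $\bar Z=Z\vee Z'$. The set $Q_1\cap Q_1'$ has area at least $cnw/k$. Take $\Gamma\in\cG_1$ and $\Gamma'\in\cG_1'$, and let $V$ be the set of points of $Q_1\cap Q_1'$ within $r$ of both.

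Suppose two points of $V$ are at distance $d$. Each is within $r'=r+n^{o(1)}$ of a vertex of $\Gamma$ and of a vertex of $\Gamma'$. If $d\ge4r'$, we compare the line through them with both axes by (G2), and obtain
\[
k\theta\le C\bar Z\widehat\theta(d)+Cr'/d.
\]
Now $\widehat\theta(d)/\theta\le(n/d)^{(1-a+\epsilon_0)/2}$ and $2+a\le2/(1-a+\epsilon_0)\le4$. Since $k\le2/\theta$, we also have $nk^{-2-a}\cdot k\theta\ge cn^{a/2}$, which absorbs the term $n^{o(1)}$ in $r'$. So $V$ has diameter at most $Cd^*$, where
\[
d^*=\bar Z^4nk^{-2-a}+\frac r{k\theta}\ge c\,(n^{a/2}+r).
\]
Thus $V$ lies within $r$ of a piece of $\Gamma$ whose ends are at most $Cd^*$ apart. By ($\Omega$3) it has area at most $Crd^*$. Summing over pairs of middle parts gives, up to a negligible error,
\[
\frac{cnw}k\,\PP\bigl(E(0,r,I)\cap E(0,r,J)\bigr)\le Cr\,\EE[M_1M_1'd^*].
\]
H\"older's inequality and Proposition \ref{p:count} now give \eqref{e:two}.
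\end{proof}

On $G_{r,n}$ the disc $B(0,r)$ has an $n$-crossing. Summing \eqref{e:one} over the caps gives $\PP(G_{r,n})\le Cr/(w\theta)=Cr/\sigma$. On $\Omega_n$, the event $D_r\ge n$ implies $G_{r,n/2}$. Hence
\begin{equation}\label{e:Dup}
\PP(D_r\ge n)\le Cr/\sigma\qquad(1\le r\le w(n/2)).
\end{equation}
This proves the upper bounds in Theorem \ref{t:depth}.\qed

\section{Bounds for the number of cars}
\subsection{Proof of Theorem \ref{t:cars} upper bound}
By translation and rotation invariance, the mean number of cars with $|u|\le n$ that meet $B(0,r)$ equals the mean area of
\[
\{x\in B(0,n):\operatorname{dist}(x,\Gamma_{(0,0)})<r\},
\]
where $\Gamma_{(0,0)}$ is the route from the origin in direction $e_0$. Applying ($\Omega$3) to this route up to its last vertex in $B(0,3n)$ bounds the mean area by $Crn$. By Markov's inequality and \eqref{e:Dup},
\[
\PP(N_r\ge n\sigma)\le\PP(D_r\ge n)+\frac{Crn}{n\sigma}\le\frac{C'r}\sigma.
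\]
This proves the upper bound.\qed

\subsection{Proof of the lower bounds}
The next proposition gives the lower bounds in both Theorem \ref{t:depth} and Theorem \ref{t:cars}.

\begin{proposition}\label{p:busy}
Let $1\le r\le\sigma$. With probability at least $cr/\sigma$, the disc $B(0,r)$ meets an edge used by at least $n\sigma$ cars that start outside $B(0,2n)$.
\end{proposition}
\begin{proof}
It suffices to find $c_0n\sigma$ cars starting outside $B(0,n)$, for some $c_0>0$. Indeed, we may then replace $n$ by a large multiple of $n$.

Consider the cars with $u\in[-3n,-2n]\times[-w,w]$ and $|\varphi|\le\theta$. Their number is Poisson with mean $2n\sigma/\pi$. Choose $z_0$ with $\PP(Z\le z_0)\ge0.9$. On $\Omega_n\cap\{Z\le z_0\}$, Lemma \ref{l:str2}(b) keeps all their routes in $\{|x_2|\le Cz_0w\}$ while they are in $B(0,5n)$. So, for a fixed large $k$, each of these routes contains a member of $\cG_k$.

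By Proposition \ref{p:count}, with probability at least $1/2$ some middle part is used by $c_0n\sigma$ of these cars. The points of $Q_k$ within $r$ of this middle part cover an area at least $rn/5$.

Let $F(x,I)$ be the event that $E(x,r,I)$ occurs and that $B(x,r)$ meets an edge used by $c_0n\sigma$ cars from outside $B(x,n)$. We have just found many $x$ for which $F(x,[-4k\theta,4k\theta])$ occurs. Averaging over $Q_k$, this event has probability at least $cr/w$. By subdividing the arc and using rotation invariance, $\PP(F(0,I))\ge cr/w$ for every cap $I$.

Let $X$ be the number of caps $I$ for which $F(0,I)$ occurs. Then $\EE X\ge cr/\sigma$, while Proposition \ref{p:caps} gives
\[
\EE X^2\le C\Bigl(\frac r\sigma+\frac{r^2}{\sigma^2}\Bigr)\le\frac{2Cr}\sigma.
\]
Hence $\PP(X\ge1)\ge(\EE X)^2/\EE X^2\ge cr/\sigma$.
\end{proof}

\section{Roads in nearby directions}\label{s:near}
We now show that long geodesics which pass close to each other in nearly the same direction use the same road.

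\begin{proposition}\label{p:sep}
Fix $R>0$ and let $r=R\sigma$. Let $\mathcal S_\delta$ be the event that $B(0,r)$ has two $n$-crossings whose headings differ by at most $\delta$ and whose sets of edges meeting $B(0,r)$ are different. Then
\[
\lim_{\delta\to0}\limsup_{n\to\infty}\PP(\mathcal S_\delta)=0.
\]
\end{proposition}

\subsection{Disjoint geodesics keep their distance}
For a path $\gamma$ and an integer $|t|\le n/4$, let $\gamma(t)$ be its first vertex with first coordinate at least $t$. By (G2), every $\Gamma\in\cG_k$ satisfies
\begin{equation}\label{e:osc}
|\Gamma(t+s)-\Gamma(t)-(s,0)|\le n^{o(1)}w(s)\qquad(s\ge1).
\end{equation}

\begin{lemma}\label{l:apart}
Fix $k\ge1$ and $\beta>0$. W.o.p., for all $\Gamma,\Gamma'\in\cG_k$ there are at most $2\beta n$ integers $|t|\le n/4$ with
\[
\Gamma'(t)\notin\Gamma\quad\text{and}\quad|\Gamma'(t)-\Gamma(t)|<wn^{-a/4}.
\]
\end{lemma}
\begin{proof}
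Let $K$ be a large integer depending on $\beta$, chosen in Step 2. Put $J=\lceil4K/\beta\rceil$ and $\eta=a/8$. For $0\le j\le J$ let $r_j=wn^{-2\eta+j\eta/J}$, and let $m_j$ be the least integer with $w(\delta_0m_j)\ge r_j$. By \eqref{e:growth},
\[
n^{1-4\eta}\le m_j\le Cn^{1-\eta}.
\]
Call a path $\gamma\subset B(0,2n)$ \emph{regular} if, for all $j$ and all $t$ in range, the first coordinate of $\gamma(t)$ is at most $t+m_0$ and $m_j/2\le|\gamma(t+m_j)-\gamma(t)|\le2m_j$. All members of $\cG_k$ are regular, by \eqref{e:osc}.

For a regular $\gamma$, let $\mathcal B_\gamma$ be the increasing event that the following objects exist.
\begin{itemize}
\item An index $j<J$ and, with $m=m_j$, a set $\mathcal T$ of at least $\beta n/(2Km)$ integers in one residue class modulo $Km$.
\item A path in $B(0,2n)$, with ends $x$ and $y$ say, that costs at most $\mu|x-y|+n^{a\eta/2}\sigma$ and has vertices in all the discs $B(\gamma(t+im),r_j)$, $t\in\mathcal T$, $0\le i\le K$, in the order of $t+im$.
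\end{itemize}

\emph{Step 1: if the conclusion fails for $\Gamma,\Gamma'$, then $\Pi\setminus\Gamma\in\mathcal B_\Gamma$.}
The vertices of $\Gamma'$ that are not on $\Gamma$ form at most two subpaths. One of them, $\gamma'$, accounts for at least $\beta n$ of the integers in the statement. The integers $|t|\le n/4$ with $\Gamma'(t)\in\gamma'$ form an interval $\mathcal I$. Put
\[
A_j=\{t\in\mathcal I:|\Gamma'(t)-\Gamma(t)|<r_j\}.
\]
These sets increase with $j$, and $\#A_0\ge\beta n$. Choose $j<J$ with $\#(A_{j+1}\setminus A_j)\le n/J$, and let $m=m_j$.

Discard the $o(n)$ elements of $A_0$ within $Km$ of the right end of $\mathcal I$. For each remaining $t$ and each $i\le K$, \eqref{e:osc} gives $t+im\in A_{j+1}$, because $r_0+n^{o(1)}w(Km)<r_{j+1}$. Next discard those $t$ for which some $t+im$ lies in $A_{j+1}\setminus A_j$. There are at most $Kn/J\le\beta n/4$ of these.

At least $\beta n/2$ integers remain, and we take for $\mathcal T$ their most popular residue class. The path $\gamma'$ visits the required discs. It is a geodesic, so it satisfies the cost bound by ($\Omega$1).

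\emph{Step 2: $\PP(\mathcal B_\gamma)$ is negligible, uniformly over deterministic regular $\gamma$.}
Fix $j$ and a residue class, and let $m=m_j$. Call $t$ \emph{costly} if
\[
\sum_{i<K}T(v_i,v_{i+1})\ge T(v_0,v_K)+\sigma(m)\quad\text{for all }v_i\in B(\gamma(t+im),r_j).
\]
Let $\xi_i$ be the infimum of $\Delta(v_i,v_{i+1})$ over these discs, and let $\zeta$ be the supremum of $|\Delta(v_0,v_K)|$. By the Euclidean triangle inequality, $t$ is costly whenever $\sum_i\xi_i-\zeta\ge\sigma(m)$.

Lemma \ref{l:gate} gives $\EE\xi_i\ge c\sigma(m)$ and $\|\xi_i\|_4\le C\sigma(m)$. By Lemma \ref{l:str1}, w.o.p.\ $\xi_i$ does not change if we delete all points of $\Pi$ further than $Cm$ from its discs. So $\Cov(\xi_i,\xi_{i'})$ is negligible once $|i-i'|$ exceeds a constant, and $\sum_i\xi_i$ has variance at most $CK\sigma(m)^2$. Lemma \ref{l:Z} at scale $Km$ gives $\EE\zeta\le CK^{1-a}\sigma(m)$. By the inequalities of Chebyshev and Markov, we can fix $K$ so that each $t$ is costly with probability at least $1-\beta/8$.

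In the same way, w.o.p.\ costliness of $t$ is determined by the points within $CKm$ of $\gamma(t)$. Along our residue class these localised events have a bounded range of dependence. The class has at most $n/(Km)$ elements in range, and $n/(Km)\ge cn^\eta$. Hoeffding's inequality, applied to boundedly many independent subfamilies, shows that w.o.p.\ at most $\beta n/(4Km)$ elements fail to be costly.

If in addition $\mathcal B_\gamma$ occurs with this $j$ and this class, then $\mathcal T$ has at least $\beta n/(4Km)$ costly elements. The corresponding stretches of the path do not overlap, and replacing any one of them by a geodesic saves $\sigma(m)$. Therefore
\[
\Delta(x,y)\le n^{a\eta/2}\sigma-\frac{\beta n}{4Km}\sigma(m)\le-cn^{a\eta}\sigma,
\]
which is impossible on $\Omega_n$. A union bound over $j$ and the residue class completes this step.

\emph{Step 3: conclusion.}
For a deterministic sequence $\gamma$ of points, the event that $\gamma$ is a geodesic in $\Pi\cup\gamma$ is decreasing in $\Pi$. By Harris' inequality it is negatively correlated with $\mathcal B_\gamma$. We integrate over regular $\gamma$ with the Mecke formula and obtain
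\begin{multline*}
\EE\,\#\{\text{regular geodesics }\gamma:\Pi\setminus\gamma\in\mathcal B_\gamma\}\\
\le\sup_\gamma\PP(\mathcal B_\gamma)\cdot\EE\,\#\{\text{regular geodesics}\}.
\end{multline*}
A geodesic is determined by its ends, so the last expectation is at most $Cn^4$. Steps 1 and 2 now prove the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{p:sep}}
Fix a large $k$. First consider pairs of caps whose midpoints are between $k\theta/2$ and $2\delta$ apart. By \eqref{e:two}, their total contribution to $\PP(\mathcal S_\delta)$ is at most $CR(k^{-a}+\delta R)$.

In the remaining case, both headings lie in one of $O(1/\theta)$ arcs of length $2k\theta$. It suffices to show that each such arc contributes $o(r/w)$, since $r/(w\theta)=R$. We may take the arc to be $[-k\theta,k\theta]$.

Work on the event of Lemma \ref{l:apart}, and take $\Gamma,\Gamma'\in\cG_k$. Suppose that $x\in Q_k$, and that both geodesics meet $B(x,r)$ but with different sets of edges. Let $t=\lfloor x_1\rfloor$. By (G2), $\Gamma(t)$ and $\Gamma'(t)$ are within $Cr$ of $x$, and $Cr=o(wn^{-a/4})$.

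If $\Gamma'(t)\notin\Gamma$, then $t$ is one of at most $2\beta n$ integers, so such $x$ cover an area at most $C\beta nr$. If $\Gamma'(t)\in\Gamma$, then an end of the common subpath of $\Gamma$ and $\Gamma'$ lies within $Cr$ of $x$, so such $x$ cover an area at most $Cr^2$. We sum over the $M_k^2$ pairs of middle parts and average over $Q_k$. The arc contributes at most $C(\beta+o(1))r/w$, with $C$ independent of $\beta$.

Letting $n\to\infty$, then $\beta\to0$ and then $k\to\infty$ gives $\limsup_n\PP(\mathcal S_\delta)\le C\delta R^2$.\qed

\section{Roads in different directions}\label{s:far}
In this section $R\ge1$ is fixed and $h=n^{-a^2/8}$. We regard $(y_c,\varphi)$ as a point of the cylinder $\RR\times\RR/2\pi\ZZ$.

\begin{lemma}\label{l:lines}
W.o.p.\ the following holds for every car with $|u|\ge n$ that either meets $B(0,R\sigma)$ or is inbound with $|y_c|\le R$. We have $u/|u|=-e_\varphi+o(1)$, and inside $B(0,4R)$ each of $\Gamma_c/\sigma$ and $\ell_c$ lies within $h^2$ of the other. Moreover, for every rectangle $A\subset\{|y|\le R\}$ with sides at least $h^2/2$,
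\begin{equation}\label{e:box}
\PP\bigl((y_c,\varphi)\in A\text{ for some inbound car with }|u|\ge n\bigr)\le C\operatorname{area}(A).
\end{equation}
\end{lemma}
\begin{proof}
Work on $\Omega_n$. In both cases the route has a vertex in $B(0,2R\sigma)$. Lemma \ref{l:str1}, applied to the chord from $q(u)$ to this vertex, gives the first claim. The same lemma shows that $|p_c|\le C\sigma$, and that chords inside $B(0,C\sigma)$ have $e_\varphi^\perp$-component at most $n^{o(1)}w(\sigma)$. As $w(\sigma)\le\sigma n^{-a^2/2}=h^4\sigma$, the second claim follows.

Now let $(y_c,\varphi)$ lie in the square of side $h^2$ centred at $(y',\varphi')$. Then $\Gamma_c$ contains an $(n/2)$-crossing of $B(\sigma y'e_{\varphi'}^\perp,3h^2\sigma)$ with heading within $2h^2$ of $\varphi'$. By \eqref{e:one}, such a crossing exists with probability at most $C(h^2\sigma/w)(h^2/\theta)=Ch^4$. Covering $A$ by such squares gives \eqref{e:box}.
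\end{proof}

Partition $\{|y|\le R\}$ into $O(h^{-3})$ rectangular \emph{cells}. The $y$-side of a cell is between $h/2$ and $h$, and its $\varphi$-side is between $h^2/2$ and $h^2$. For a cell $\tau$, let $Y_\tau$ be the number of inbound cars with $n\le|u|\le n^2$ and $(y_c,\varphi)\in\tau$.

\begin{proposition}\label{p:ind}
Fix $\delta>0$. Let $\mathcal T_1,\mathcal T_2$ be sets of cells such that every direction in $\mathcal T_1$ is at least $\delta$ away, modulo $\pi$, from every direction in $\mathcal T_2$. Then, uniformly over numbers $f_\tau\in[0,n]$,
\[
\Cov\Bigl(\exp\Bigl(-\sum_{\tau\in\mathcal T_1}f_\tau Y_\tau\Bigr),\ \exp\Bigl(-\sum_{\tau\in\mathcal T_2}f_\tau Y_\tau\Bigr)\Bigr)\longrightarrow0.
\]
\end{proposition}

For the rest of this section, all cars have $n\le|u|\le n^2$.

\subsection{Detecting a road by sprinkling}
To the cell $\tau=[y,y']\times[\varphi,\varphi']$ we attach the tube
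\[
U_\tau=\{x:0\le\langle x,e_\varphi\rangle\le\sigma,\ \ y\sigma\le\langle x,e_\varphi^\perp\rangle\le y'\sigma\}.
\]
Let $\Pi'$ be an independent Poisson process of \emph{red} points on the union of the tubes, with intensity $\rho=h^{-1/4}/\sigma$. Put $\Pi^\tau=\Pi\cup(\Pi'\cap U_\tau)$.

Write $V\le h\sigma^2$ for the area of $U_\tau$. At a configuration with $l$ points in $U_\tau$, the law of $\Pi^\tau$ has density $(1+\rho)^le^{-\rho V}$ with respect to the law of $\Pi$. Under the law of $\Pi^\tau$ we have $l\le V+\sqrt V\log n$ w.o.p. Since $\rho\sqrt V\le h^{1/4}$, the density is then at most $1+o(1)$. So for all functions $0\le g\le1$,
\begin{equation}\label{e:contig}
\EE g(\Pi^\tau)\le(1+o(1))\,\EE g(\Pi)+\text{negligible}.
\end{equation}
The density also has bounded second moment. Hence, uniformly in $d\ge n$, each $\Pi^\tau$ belongs to $\Omega_d$ except with probability $O(d^{-A})$, for every $A$.

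We first replace the routes by finite trips. For a car $c$ put $v_c=u+Me_\varphi$. As $M\to\infty$, every subsequential limit of the geodesics from $q(u)$ to $q(v_c)$ has direction $e_\varphi$, by Lemma \ref{l:str1}. So these geodesics converge to $\Gamma_c$. We fix $M=M(n)\ge n^{10}$ so large that w.o.p., for all cars and in all of the environments $\Pi$ and $\Pi^\tau$, the finite geodesic agrees with the route until it leaves $B(0,n^3)$. By Lemma \ref{l:str1}, w.o.p.\ neither returns to $B(0,n)$ afterwards. All estimates below are uniform in $M$.

Let $T^\tau$ be the passage time in $\Pi^\tau$, and let $s=h^{-1/5}$. Define
\[
W_{c,\tau}=T(u,v_c)-T^\tau(u,v_c),\qquad
X_\tau=\sum_c\exp\Bigl(\frac{W_{c,\tau}\wedge s-s}{\sqrt s}\Bigr).
\]
The sum is over all cars whose direction lies in the $\varphi$-side of $\tau$. The variable $X_\tau$ is a smoothed version of $Y_\tau$.

\begin{lemma}\label{l:smooth}
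Uniformly over $f_\tau\in[0,n]$, we have $\sum_\tau\EE|e^{-f_\tau X_\tau}-e^{-f_\tau Y_\tau}|\to0$.
\end{lemma}
\begin{proof}
Define $Y_\tau^+$ and $Y_\tau^-$ like $Y_\tau$, but with the $y$-side of $\tau$ respectively extended and shortened by $C_2h^2$ at both ends. Here $C_2$ is a large constant. We claim that w.o.p.
\begin{equation}\label{e:sandwich}
Y_\tau^-(\Pi)\le X_\tau\le Y_\tau^+(\Pi^\tau)+n^5e^{-\sqrt s}.
\end{equation}
If $W_{c,\tau}\ne0$, the route of $c$ in $\Pi^\tau$ uses a point of $U_\tau$. By Lemma \ref{l:lines}, applied with a larger $R$, the car is then counted in $Y_\tau^+(\Pi^\tau)$. Each of the other cars, of which there are at most $n^5$, contributes $e^{-\sqrt s}$. This proves the second inequality.

For the first, we show that a car counted in $Y_\tau^-(\Pi)$ has $W_{c,\tau}\ge s$. By Lemma \ref{l:lines}, its route has a piece of diameter at least $\sigma/2$ at distance at least $h^2\sigma$ from the complement of $U_\tau$. Put $b=(2n)^{\epsilon_n}$, and choose $\sigma n^{-o(1)}$ vertices on this piece at mutual distance at least $10b$. By ($\Omega$2), the route leaves the disc of radius $b$ around each of them in at most $n^{o(1)}$ steps, each of length at most $2b$. So one of these steps has length $l\ge n^{-o(1)}$.

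A red point within $l/10$ of the midpoint of that step can be inserted into the path. This lowers the cost by at least $l^\alpha-2(0.6\,l)^\alpha\ge l^\alpha/4$. The discs around the selected midpoints are disjoint and lie in $U_\tau$. They contain red points independently, each with probability at least $\rho n^{-o(1)}$. So w.o.p.\ the total saving is at least $\rho\sigma n^{-o(1)}=h^{-1/4}n^{-o(1)}\ge s$. This proves \eqref{e:sandwich}.

Let $g(x)=1-e^{-f_\tau x}$. By \eqref{e:sandwich} and \eqref{e:contig}, up to negligible terms,
\begin{align*}
\EE|g(X_\tau)-g(Y_\tau)|&\le\EE\bigl[g(Y_\tau^+(\Pi^\tau))-g(Y_\tau^-)\bigr]+\EE\bigl[g(Y_\tau)-g(Y_\tau^-)\bigr]\\
&\le o(1)\,\PP(Y_\tau^+>0)+2\,\PP(Y_\tau^+\ne Y_\tau^-).
\end{align*}
By \eqref{e:box} the right side is $o(h^3)+O(h^4)$, and there are $O(h^{-3})$ cells.
\end{proof}

\subsection{Proof of Proposition \ref{p:ind}}
Let $X_i=\sum_{\tau\in\mathcal T_i}f_\tau X_\tau$ and $F_i=e^{-X_i}$. By Lemma \ref{l:smooth}, it suffices to show that $\Cov(F_1,F_2)\to0$. The two variables use disjoint, hence independent, families of cars. It is therefore enough to bound their conditional covariance given the cars, uniformly in the cars.

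Given the cars, $F_1$ and $F_2$ are functions of the two-coloured Poisson process $\omega=(\Pi,\Pi')$. Let $\lambda$ be its intensity measure. By Proposition \ref{p:tools},
\begin{equation}\label{e:cov}
\Cov(F_1,F_2)=\int_0^1\!\!\int\EE\bigl[D_pF_1(\omega)\,D_pF_2(\omega_t)\bigr]\,\lambda(dp)\,dt.
\end{equation}
Let $\gamma_{c,\tau}$ be the union of the vertex sets of the two geodesics that define $W_{c,\tau}$. Deleting a point $p$ can change $W_{c,\tau}$ only if $p\in\gamma_{c,\tau}$. Call $\omega$ \emph{$d$-good} if $\Pi$ and all the $\Pi^\tau$ belong to $\Omega_d$. For $d\ge n$, the Mecke formula gives
\begin{equation}\label{e:bad}
\int_{B(0,d^3)}\PP(\omega+\delta_p\text{ is not $d$-good})\,\lambda(dp)=O(d^{-A})\quad\text{for every }A.
\end{equation}

\emph{Distant points.} Let $d\ge n^3$ and $d\le|p|\le2d$. If $p\in\gamma_{c,\tau}$ in a $d$-good configuration, then Lemma \ref{l:str1} shows that $\arg p$ is within $o(1)$ of the direction of $c$. This cannot hold for both $\mathcal T_1$ and $\mathcal T_2$. So the product in \eqref{e:cov} vanishes when $\omega+\delta_p$ and $\omega_t+\delta_p$ are both $d$-good.

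We sum \eqref{e:bad} over dyadic $d\ge n^3$, and also use it with $d=n$. Up to a negligible error, we may thus restrict \eqref{e:cov} to $|p|<n^3$ and to the event that $\omega+\delta_p$ and $\omega_t+\delta_p$ are both $n$-good. Call the restricted inner integral $K(t)$. Trivially $|K(t)|\le Cn^6$.

\emph{The effect of one point.} Let $\omega$ be $n$-good, and let $p$ be a point of $\omega$ with $|p|<n^3$. Deleting $p$ changes each $W_{c,\tau}$ by at most $n^{o(1)}$. Indeed, if $p$ is an interior vertex of a geodesic, we can join its two neighbours directly. If $p=q(u)$, then ($\Omega$2) provides a replacement within distance $n^{o(1)}$.

So each term of $X_i$ changes by a factor $1+O(n^{o(1)}s^{-1/2})$, and only the terms with $p\in\gamma_{c,\tau}$ change. We may assume $X_i>0$, as otherwise $F_i$ is constant. Let $\pi^i_{c,\tau}$ be the fraction of $X_i$ contributed by the term $(c,\tau)$. Since $X_ie^{-X_i/2}\le1$, we obtain
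\begin{equation}\label{e:grad}
|F_i(\omega)-F_i(\omega-\delta_p)|\le n^{o(1)}s^{-1/2}\sum_{c,\tau}\pi^i_{c,\tau}(\omega)\,\mathbf 1\{p\in\gamma_{c,\tau}(\omega)\}.
\end{equation}

\emph{The overlap.} Take $\gamma_{c,\tau}$ with $\tau\in\mathcal T_1$ and $\gamma_{c',\tau'}$ with $\tau'\in\mathcal T_2$, in two possibly different $n$-good configurations. Suppose they share two points of $B(0,n^3)$ at distance $d\ge1$. By Lemma \ref{l:str1}, the line through these points makes an angle at most $n^{o(1)}\theta(d)+o(1)$ with the directions of both cars. These directions are $\delta$ apart, so $d\le n^{o(1)}$. By ($\Omega$2), the two sets share at most $n^{o(1)}$ points of $B(0,n^3)$.

The points common to $\omega$ and $\omega_t$ form a Poisson process with intensity $t\lambda$, independent of the other points of $\omega$ and $\omega_t$. We apply the Mecke formula to this process and then use \eqref{e:grad}. The weights $\pi^i_{c,\tau}$ sum to $1$ and do not depend on $p$. So the overlap bound gives $|K(t)|\le n^{o(1)}/(st)$. Finally,
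\[
\int_0^1\min\Bigl\{Cn^6,\frac{n^{o(1)}}{st}\Bigr\}dt\le\frac{n^{o(1)}}s\longrightarrow0,
\]
because $s$ is a positive power of $n$.\qed

\section{The road layout and the distance to a busy road}
We use the following form of the Erlang--L\'evy characterisation \cite[Chapter 12]{Kal}. Consider a locally finite point process of lines, possibly marked. Suppose that almost surely no two of its points have the same direction, and that each given direction is almost surely absent. If its restrictions to disjoint arcs of directions are independent, then it is a Poisson process.

\subsection{Proof of Theorem \ref{t:poisson}}
Let $\vec\Lambda_n$ be the set of pairs $(y_c,\varphi)$ of inbound cars with $|u|\ge n$. The Fell topology is compact, so we may consider a subsequential limit $\vec\Lambda$ in distribution. Let $\Lambda$ be the corresponding set of unoriented lines.

\emph{$\Lambda$ is a Poisson process.} By \eqref{e:box}, $\vec\Lambda$ meets an open rectangle in $\{|y|\le R\}$ with probability at most $C$ times its area. So $\vec\Lambda$ is locally finite, with locally bounded intensity. In particular each given direction is almost surely absent.

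Two distinct parallel lines of $\Lambda$ are limits of routes that have nearly the same heading and different edges near the origin. By Lemma \ref{l:lines} and Proposition \ref{p:sep} at scale $n/2$, this has probability zero.

Let $A_1,A_2$ be finite unions of bounded rectangles whose directions are separated modulo $\pi$. Apply Proposition \ref{p:ind} with $f_\tau=n$ to the cells contained in $A_1$ and in $A_2$. Cells meeting the boundaries can be ignored by \eqref{e:box}, and cars with $|u|>n^2$ by \eqref{e:Dup}. We find that the events $\{\vec\Lambda\cap A_i=\emptyset\}$ are independent. Such events determine the restrictions of $\vec\Lambda$. By induction, the restrictions of $\Lambda$ to finitely many disjoint arcs are independent. So $\Lambda$ is Poisson.

\emph{The intensity is a multiple of $d\ell$.} The law of $\vec\Lambda$ is rotation invariant, so its intensity has the form $\lambda_0(dy)\,d\varphi$. Translations need an argument, because the condition $|u|\ge n$ refers to the origin.

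For $x\in\RR^2$, let $\vec\Lambda^x$ be the limit obtained with the condition $|u-\sigma x|\ge n$ instead, taken jointly with $\vec\Lambda$ along a further subsequence. By Lemma \ref{l:lines}, it has the law of $\vec\Lambda$ with all lines translated by $x$. Since $u/|u|=-e_\varphi+o(1)$ for the cars concerned,
\[
\vec\Lambda\subset\vec\Lambda^x\ \text{ on }\{\langle x,e_\varphi\rangle>0\},\qquad
\vec\Lambda\supset\vec\Lambda^x\ \text{ on }\{\langle x,e_\varphi\rangle<0\}.
\]
The first inclusion shows that $\lambda_0$ is dominated by its shift by $\langle x,e_\varphi^\perp\rangle$, for almost every such $\varphi$. These shifts are dense in $\RR$ and take both signs, so $\lambda_0$ is a multiple of Lebesgue measure. Then $\vec\Lambda$ and $\vec\Lambda^x$ have the same intensity, and both inclusions are almost surely equalities. So $\Lambda$ is invariant in law under all rigid motions, and its intensity is $\lambda_1\,d\ell$ for some $\lambda_1\ge0$.

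\emph{Conclusion.} By Lemma \ref{l:lines}, along our subsequence $\cR_n/\sigma$ converges to the union of the lines of $\Lambda$. In particular,
\[
\PP\bigl(\cR_n\cap B(0,t\sigma)=\emptyset\bigr)\longrightarrow e^{-\lambda_1t}\qquad(t>0).
\]
Theorem \ref{t:depth} shows that $c\le\lambda_1\le C$, with constants independent of the subsequence. Define
\[
s_n=\inf\{s:\PP(\cR_n\cap B(0,s)=\emptyset)\le e^{-1}\}.
\]
Then $s_n/\sigma\to1/\lambda_1$ along the subsequence, and $\cR_n/s_n$ has the stated limit along it. Every sequence $n\to\infty$ has such a subsequence, so the theorem follows.\qed

\subsection{Proof of Theorem \ref{t:traffic}}
For $\beta>0$, let $\cM_n^\beta$ be the part of $\cM_n$ due to cars with $|u|\ge\beta n$. Given $\varphi$ and $\langle u,e_\varphi\rangle$, the law of $\sigma y_c-\langle u,e_\varphi^\perp\rangle$ does not depend on $\langle u,e_\varphi^\perp\rangle$. So the mean number of cars with $-\beta n<\langle u,e_\varphi\rangle<0$ and $|y_c|\le R$ is $2R\sigma\beta n$. Therefore
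\begin{equation}\label{e:near}
\EE(\cM_n-\cM_n^\beta)\{|y|\le R\}\le2R\beta.
\end{equation}
For large $\beta$, \eqref{e:Dup} shows that $\cM_n^\beta$ charges $\{|y|\le R\}$ with probability at most $CR\beta^{-a}$. Together these two bounds give tightness.

Pass to a subsequence along which $\cM_n$, the measures $\cM_n^\beta$ for $\beta=1,\frac12,\frac13,\dots$, and the supports of the latter converge jointly. Call the limiting measures $\cM$ and $\cM^\beta$. By \eqref{e:near}, $\cM^\beta$ increases to $\cM$ as $\beta\downarrow0$.

The previous proof, at scale $\beta n$, shows that $\cM^\beta$ is carried by a locally finite set of lines with no two parallel and with any given direction absent. So $\cM=\sum_im_i\delta_{\ell_i}$, and the lines $\ell_i$ have the last two properties as well.

Apply Proposition \ref{p:ind} at scale $\beta n$, with $f_\tau$ equal to $1/(n\sigma)$ times the value of a continuous test function at the centre of $\tau$. It shows that the Laplace functional of $\cM^\beta$ factorises over separated sets of directions. Letting $\beta\downarrow0$, the same holds for $\cM$. So $(\ell_i,m_i)$ is a Poisson process.

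Its law is rotation invariant. Moving the origin by $\sigma x$ translates the lines of distant cars up to an error $o(1)$, by Lemma \ref{l:lines}, and the nearby cars are controlled by \eqref{e:near}. So the law is also translation invariant, and the intensity has the form $d\ell\,\nu(dm)$.

The process $t\mapsto\cM\{|y|\le t\}$ is a subordinator with L\'evy measure $\nu$. Proposition \ref{p:busy} gives the first of the following bounds for small $t$, and \eqref{e:Dup} and \eqref{e:near} give the second:
\[
\PP(\cM\{|y|\le t\}\ge1)\ge ct,\qquad\PP(\cM\{|y|\le t\}>\tfrac12)\le Ct.
\]
Dividing by $t$ and letting $t\to0$ shows that every subsequential limit satisfies
\begin{equation}\label{e:nu}
c\le\nu([1,\infty))\le C.
\end{equation}

For $m>0$, define $n'$ by $n'\sigma(n')=m\,n\sigma(n)$. Along a further subsequence, $\sigma(n)/\sigma(n')$ converges to some $\varsigma_m\in(0,\infty)$. The measure $\cM_{n'}$ is $\cM_n/m$ with all lines dilated by the factor $\sigma(n)/\sigma(n')$. Applying \eqref{e:nu} to its limit gives $\nu([m,\infty))\asymp\varsigma_m$. By \eqref{e:growth}, $\varsigma_m\to\infty$ as $m\to0$. If $\sigma(n)\asymp n^\chi$, then $\varsigma_m\asymp m^{-\chi/(1+\chi)}$.\qed

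\subsection{Proof of Corollary \ref{c:dist}}
The first bound follows from Theorem \ref{t:cars}. For the second, pass to a subsequence as in the previous proof. We have $\nu([2,\infty))\ge c$. So with probability at least $1-e^{-ct}$, the limit $\cM$ has an atom of mass at least $2$ on a line that meets $B(0,t)$.

Fix a small $\beta$, and then a small $\delta$. With nearly the same probability, for large $n$ there are $n\sigma$ cars from outside $B(0,\beta n)$ that meet $B(0,t\sigma)$ and whose directions agree modulo $\pi$ up to $\delta$. By Proposition \ref{p:sep} at scale $\beta n/2$, outside an event of small probability they all use the same edges in this disc. Then $L_n\le t\sigma$.\qed

\appendix
\section{Appendix: Auxiliary estimates}
We start with the general facts about Poisson processes that we used besides the Mecke formula.

\begin{proposition}\label{p:tools}
Let $\omega$ be a Poisson process with intensity measure $\lambda$.
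\begin{enumerate}[label=(\roman*),font=\normalfont]
\item \textup{(Harris inequality, \cite[Chapter 20]{LP}.)} An increasing event and a decreasing event are negatively correlated.
\item \textup{(BK inequality, \cite{vdB}.)} Let $\mathcal A$ be an increasing event determined by the points of $\Pi$ in a bounded region. Then $\Pi$ has $l$ disjoint subsets belonging to $\mathcal A$ with probability at most $\PP(\mathcal A)^l$.
\item \textup{(Covariance identity, \cite[Chapter 20]{LP}.)} Put $D_pF(\omega)=F(\omega+\delta_p)-F(\omega)$. Obtain $\omega_t$ by keeping each point of $\omega$ with probability $t$ and adding an independent Poisson process of intensity $(1-t)\lambda$. If $F_1,F_2$ are bounded and $\int\EE(D_pF_i)^2\lambda(dp)<\infty$, then \eqref{e:cov} holds.
\end{enumerate}
\end{proposition}
In Section \ref{s:far} the integrability condition holds because the number of vertices of a finite geodesic has finite mean.

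The remaining lemmas are consequences of Theorem \ref{t:BSS}. The chaining is of the kind used in \cite{BHS,BSS}, and the straightness argument goes back to Newman \cite{New}.

\begin{lemma}\label{l:Z}
Every moment of $Z$ is bounded uniformly in $n\ge1$. The same holds with any $\epsilon>0$ in place of $\epsilon_0$.
\end{lemma}
\begin{proof}
Let $p$ be large. By Theorem \ref{t:BSS}, $\|\Delta(x,y)\|_p\le C\sigma(|x-y|)$. The supremum of $T$ over a disc of bounded radius also has all moments, because $T(x,y)\le|q(x)-q(y)|^\alpha$.

Let $r\ge1$ and $U_r=[r,2r]\times[-w(r),w(r)]$. Put $r_j=2^{-j}r$, and let $j_*$ be the last index with $r_j\ge1$. For $x\in U_r$ let $x^{(0)}=0$. For $1\le j\le j_*$, let $x^{(j)}$ be the point of the grid $(r_j/8)\ZZ\times w(r_j)\ZZ$ nearest to $x-(r_j,0)$.

The step $x^{(j)}-x^{(j-1)}$ has first coordinate of order $r_j$ and second coordinate $O(w(r_j))$. So its length exceeds its first coordinate by $O(\sigma(r_j))$. As $x$ varies, at most $C16^j$ steps occur at level $j$, and $|x-x^{(j_*)}|\le C$. Hence
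\[
\Bigl\|\sup_{x\in U_r}(T(0,x)-\mu x_1)_+\Bigr\|_p\le C\sum_{j\le j_*}16^{j/p}\sigma(r_j)\le C\sigma(r).
\]
For $x\in-U_r$ and $y\in U_r$, put $z=(3r,0)$ and use
\[
T(-z,z)-T(-z,x)-T(y,z)\le T(x,y)\le T(x,0)+T(0,y).
\]
This gives
\begin{equation}\label{e:boxes}
\Bigl\|\sup_{x\in-U_r,\,y\in U_r}|\Delta(x,y)|\Bigr\|_p\le C\sigma(r),
\end{equation}
and the same bound holds for the image of this pair of boxes under a rigid motion.

Now consider the pairs with $L\le H(x,y)\le2L$, where $L$ is a power of $2$. They lie in a $4Ln\times4Lw$ rectangle and have $d\ge n/(2L)$. Cut this rectangle into $O(L^8)$ pieces of size at most $cL^{-3}n\times cL^{-3}w$.

If $d\ge3$, the sine of the angle between $y-x$ and the horizontal is at most $8L^2\theta$. Also $w(d/3)\ge w/(6L)$. So, for small $c$, the pieces containing $x$ and $y$ fit into a rigid image of $(-U_{d/3},U_{d/3})$, and \eqref{e:boxes} applies to them. If $d<3$, then $n\le6L$, and we use the local bound on $O(L^4)$ discs.

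The supremum of $|\Delta|/\sigma(d)$ over these pairs thus has $p$-norm at most $CL^{16/p}$. Multiply by $L^{-\epsilon}$ and sum over $L$, taking $p>16/\epsilon$.
\end{proof}

\begin{lemma}\label{l:omega}
If $\epsilon_n\to0$ slowly enough, then $\Omega_n$ holds w.o.p.
\end{lemma}
\begin{proof}
By a diagonal argument it suffices to treat a fixed small $\epsilon$ in place of $\epsilon_n$. Then ($\Omega$1) follows from Lemma \ref{l:Z}, because $H(x,y)\le C(n+|x|+|y|)^2$. Property ($\Omega$2) follows from Poisson tail bounds and a union bound over $\ZZ^2$.

For ($\Omega$3), choose $b$ with $\int e^{-b|x|^\alpha}dx=e^{-2}$. Consider the self-avoiding paths that start in $B(0,10n)$, have $l$ edges and cost at most $l/b$. By the Mecke formula their mean number is at most $Cn^2e^le^{-2l}$. So w.o.p.\ a geodesic of cost $t$ that starts in this disc has at most $bt+\log^2n$ edges. Its length is at most its cost plus its number of edges. Finally, ($\Omega$1) gives $t\le C(|x-y|+n^{a/2})$.
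\end{proof}

\begin{lemma}\label{l:str0}
There are $c_1,C>0$ with the following property. Let $\Gamma$ be a geodesic from $x$, and let $\psi>0$ be a function such that $d^{a/4}\psi(d)$ is non-increasing on $[1,\infty)$. Suppose that, whenever $\psi(d)\le c_1$,
\begin{itemize}
\item all edges of $\Gamma$ with an end within $2d$ of $x$ have length at most $d$, and
\item $|\Delta(y,z)|\le d\psi(d)^2$ for all vertices $y,z$ of $\Gamma$ within $3d$ of $x$.
\end{itemize}
If $y\prec z$ are vertices with $d=|y-x|\ge1$ and $\psi(d)\le c_1$, then $|z-x|\ge d/2$ and $\angle(y-x,z-x)\le C\psi(d)$.
\end{lemma}
\begin{proof}
First suppose that $|z-x|\le3d$. Passage times add along $\Gamma$, so
\[
|x-y|+|y-z|-|x-z|\le3d\psi(d)^2/\mu.
\]
The left side is at least $2(d-|z-x|)$, which gives $|z-x|\ge d/2$ if $c_1$ is small. By the cosine rule it is then at least $cd\,\angle(y-x,z-x)^2$.

In general, start from $y$ and move repeatedly to the first later vertex whose distance from $x$ has at least doubled, stopping at $z$. Each move at most triples the distance, so the first case applies to it. The angles are dominated by a geometric series.
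\end{proof}

When $\psi(d)>c_1$, the bound on the angle is trivial for a large enough $C$.

\begin{lemma}\label{l:str1}
On $\Omega_n$, let $x\prec y\prec z$ be vertices of any geodesic, and let $d=|y-x|\vee1$. Then
\[
\angle(y-x,z-x)\le C(n+|x|+d)^{\epsilon_n}\theta(d).
\]
If the right side is smaller than a suitable constant, then $|z-x|\ge d/2$. For a route, $z-x$ may be replaced by its direction in the bound on the angle.
\end{lemma}
\begin{proof}
Apply Lemma \ref{l:str0} with $\psi(d)=C(n+|x|+d)^{\epsilon_n}\theta(d)$. Its second hypothesis follows from ($\Omega$1). Its first follows from ($\Omega$2), since $\theta(d)\ge d^{-1/2}$.
\end{proof}

\begin{lemma}\label{l:str2}
Fix $k\ge1$. The following hold on $\Omega_n$.
\begin{enumerate}[label=(\alph*),font=\normalfont]
\item Let $\Gamma\subset B(0,2n)$ be a geodesic with vertices $p\prec v$ such that $|p_2|,|v_2|\le kw$ and $v_1-p_1\ge n/2$. Then $\Gamma\subset\{|x_2|\le CZw\}$, and every chord of length $d\ge1$ has argument at most $\min\{CZ\widehat\theta(d),n^{o(1)}\theta(d)\}$ in absolute value.
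\item Let $\Gamma$ be a half-infinite geodesic from a point $x$ with $\|x\|\le k$, with direction $|\varphi|\le k\theta$. Then its vertices $y\in B(0,kn)$ satisfy $|y_2|\le CZw$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $A=1\vee\sup_{y\in\Gamma}\|y\|/(1+|y|/n)$, and note that $A\le2/\theta$. Put
\[
\psi(d)=C(ZA^{\epsilon_0})^{1/2}\,\widehat\theta(d).
\]
Then $\psi(n)=o(1)$, and $\psi(d)\le c_1$ forces $d\ge n^{\epsilon_0/2}$. By the definition of $Z$ and by ($\Omega$2), Lemma \ref{l:str0} applies with this $\psi$ from any vertex of $\Gamma$ in $B(0,2kn)$, in either direction along $\Gamma$.

(a) Let $u'$ and $v'$ be the first and last vertices of $\Gamma$. For a chord $y-x$ of length $d$, we compare $y-x$ with $v'-x$ from the base point $x$. We then compare $v'-x$ with $v'-u'$ from the base point $v'$. This gives $\angle(y-x,v'-u')\le C\psi(d)$.

Applying this also to $v-p$, we get $|\arg(y-x)|\le C\psi(d)$ for all chords. As $d\psi(d)$ is increasing, all vertices have $|y_2|\le Cn\psi(n)$. Hence $A\le C(ZA^{\epsilon_0})^{1/2}$, and so $(ZA^{\epsilon_0})^{1/2}\le CZ$. This proves the bounds involving $Z$. The same two comparisons made with Lemma \ref{l:str1} give the bound $n^{o(1)}\theta(d)$.

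(b) Letting $z\to\infty$ in Lemma \ref{l:str0} gives $|\arg(y-x)|\le k\theta+C\psi(d)$, where $d=|y-x|\vee1$. So $|y_2|\le C(n+d)\psi(n)$. Again $A\le C(ZA^{\epsilon_0})^{1/2}$, and the claim follows.
\end{proof}

The last lemma says that a path forced through two narrow gates pays a price on average. It is the only place where the lower bound in Theorem \ref{t:BSS}(ii) is used.

\begin{lemma}\label{l:gate}
There are $\delta_0,c,C>0$ such that the following holds for all large $m$. Let $m/2\le|z-z'|\le2m$ and $\rho\le w(\delta_0m)$, and put
\[
\xi=\inf\{\Delta(x,y):x\in B(z,\rho),\ y\in B(z',\rho)\}.
\]
Then $\EE\xi\ge c\sigma(m)$ and $\|\xi\|_4\le C\sigma(m)$.
\end{lemma}
\begin{proof}
The moment bound is Lemma \ref{l:Z} at scale $m$. Extend the segment from $z$ to $z'$ by $2\delta_0m$ at each end, and call the new ends $z^-$ and $z^+$. The polygon $z^-,x,y,z^+$ is longer than the segment from $z^-$ to $z^+$ by at most $C\rho^2/(\delta_0m)\le C\sigma(\delta_0m)$. The triangle inequality for $T$ therefore gives
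\[
\Delta(x,y)\ge\Delta(z^-,z^+)-\Delta(z^-,x)-\Delta(y,z^+)-C\sigma(\delta_0m).
\]
Use Theorem \ref{t:BSS}(ii) for the first term, and Lemma \ref{l:Z} at scale $\delta_0m$ for the suprema of the next two. We obtain $\EE\xi\ge(c-C\delta_0^a)\sigma(m)$, and it remains to choose $\delta_0$ small.
\end{proof}

\end{document}
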